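\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\pa}{\partial}

\begin{document}

\title{The holomorphic anomaly equation at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each degree, the Gromov--Witten partition function of local $\PP^2$ is a rational function of $y=e^{i\lambda}$. Lho and Pandharipande proved finite generation and the holomorphic anomaly equation for its expansion at $y=1$. We prove both statements, together with a conifold gap, for the expansion at every root of unity.

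The proof rests on a cubic identity for the partition function, exact in $y$, which deforms the equation of the Hesse pencil. At a root of unity of order $b$, the Hesse pencil is replaced by a Halphen pencil of index $b$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Expansions of the partition function}
Let $N_{g,d}$ be the Gromov--Witten invariants of the total space $K\PP^2$ of the canonical bundle of $\PP^2$. Set
$$Z(Q,y)=\exp\Big(\sum_{g\ge0}\sum_{d>0}N_{g,d}\,\lambda^{2g-2}Q^d\Big),\qquad y=e^{i\lambda},$$
and $\cF_0(Q)=\sum_{d>0}N_{0,d}Q^d$. By \cite{Ko,Pe},
\begin{equation}\label{gv}
\log Z=\sum_{d,k>0}\frac{Q^{kd}}{k}\sum_{g\ge 0}n_{g,d}\,(2-y^k-y^{-k})^{g-1},
\end{equation}
where the $n_{g,d}$ are integers and the sum over $g$ is finite for each $d$. The coefficients of $\log Z$ are therefore rational in $y$, with poles at roots of unity. The genus expansion is the Laurent expansion at just one of these poles.

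Let $\zeta$ be a root of unity of order $b$. By \eqref{gv}, we can define series $\cF^\zeta_g$ by
\begin{equation}\label{expn}
\log Z(Q,\zeta e^{i\lambda})-\frac{\log Q}{12}
=\frac{\cF_0(Q^b)}{b^3\lambda^2}+\sum_{g=1,\frac32,2,\ldots}\lambda^{2g-2}\cF_g^\zeta(Q).
\end{equation}
For $\zeta=1$, only integral $g$ occur. Up to degree $0$ constants, we then obtain the Gromov--Witten potentials, which become the stable quotient series of \cite{LP} under the mirror map. For $\zeta\ne1$, the series $\cF_g^\zeta$ involve the invariants $n_{h,d}$ of all genera $h$ at once.

\subsection{Earlier work}
The main results of \cite{LP} place $\cF^1_g$ in a ring $\CC[L^{\pm1}][A_2]$ and compute its derivative with respect to $A_2$. Coates and Iritani \cite{CI} gave another proof and established quasi-modularity. Regularity at the orbifold point was proven in \cite{CI,LP2}. The conifold gap was proven by Brini \cite{Br}; see also \cite{CGYZ,CCFZ}. There are versions of the anomaly equation for $\PP^2$ relative to a cubic \cite{BFGW} and for the refined theory \cite{BS}. All of these results concern the expansion at $y=1$.

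Roots of unity have been studied for the quantum mirror map by Hatsuda, Katsura, and Tachikawa \cite{HKT}, and for Nahm sums and related series in \cite{GSWZ}. We know of no earlier finite generation statement or anomaly equation for \eqref{expn} with $\zeta\neq1$.

\subsection{Holomorphic anomaly for $K\PP^2$ at $\zeta$}\label{statements}
Let $\DD=q\frac{d}{dq}$. The following series are those of \cite{LP}:
\begin{gather*}
T=\log q+3\sum_{d>0}\frac{(3d-1)!}{(d!)^3}(-q)^d,\qquad L=(1+27q)^{-1/3},\\
C_1=\DD T,\qquad X=\frac{\DD C_1}{C_1},\qquad A_2=\frac{1}{L^3}\Big(3X+1-\frac{L^3}{2}\Big).
\end{gather*}
The mirror map at $\zeta$ is
$$Q=\exp(T/b)=q^{1/b}+\cdots .$$
The series $A_2$ is transcendental over $\CC(q)$, since it has infinitely many branches. Hence $\pa/\pa A_2$ is well defined on polynomials in $A_2$ with algebraic coefficients. Define $P_n$ by
\begin{equation}\label{Pn}
C_1^{1/2}\exp\Big(\sum_{g\ge1}\lambda^{2g-2}\cF^\zeta_g\Big)=\sum_{n\ge0}\lambda^nP_n .
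\end{equation}

\begin{Thm}\label{fg}
For every root of unity $\zeta$, there is a finite extension $\KK_\zeta\subset\CC((q^{1/12b}))$ of $\CC(q)$, unramified outside $\{0,-\frac1{27},\infty\}$, with the following properties.
\begin{enumerate}
\item[(i)] $P_0\in\KK_\zeta$, and $\cF_g^\zeta\in\KK_\zeta[A_2]$ for $g>1$.
\item[(ii)] For $g>1$, the degree of $\cF^\zeta_g$ in $A_2$ is at most $3g-3$.
\item[(iii)] $\pa^k\cF_g^\zeta/\pa T^k\in C_1^{-k}\,\KK_\zeta[A_2]$ for $g\ge1$ and $k\ge1$.
\item[(iv)] The coefficients of $P_n\in\KK_\zeta[A_2]$ have poles only over $q=0$ and $q=-\frac1{27}$. At $q=0,-\frac1{27},\infty$, all of their branches are respectively
$$O(q^{-1/12b}),\qquad O\big((1+27q)^{-n-b/12}\big),\qquad O(q^{-1/6}).$$
\end{enumerate}
\end{Thm}

\begin{Thm}\label{hae}
For every root of unity $\zeta$ and every $g>1$,
$$\frac{1}{C_1^2}\frac{\pa\cF^\zeta_g}{\pa A_2}
=\frac{b^3}{2}\sum_{\substack{g_1+g_2=g\\ g_1,g_2\ge1}}\frac{\pa\cF^\zeta_{g_1}}{\pa T}\frac{\pa\cF^\zeta_{g_2}}{\pa T}
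+\frac{b^3}{2}\frac{\pa^2\cF^\zeta_{g-1}}{\pa T^2}.$$
Here the genera lie in $\frac12\ZZ$, and $\cF^\zeta_{1/2}=0$.
\end{Thm}

By part (iv), the anomaly equation determines each $P_n$ from the preceding ones up to finitely many constants. For $\zeta=1$, we recover Theorems 1 and 2 of \cite{LP}, with $L$-degrees in the range $[0,6g-6]$; see Section \ref{examples}.

\subsection{The conifold gap at $\zeta$}
Near $q=-\frac1{27}$, set
$$C^{\mathsf c}=\frac{i}{\sqrt3}\,{}_2F_1\big(\tfrac13,\tfrac23;1;1+27q\big),\qquad
t^{\mathsf c}=\frac1b\int_{-1/27}^qC^{\mathsf c}\,\frac{dq}{q}.$$
Define $A_2^{\mathsf c}$ by the formula for $A_2$, with $C^{\mathsf c}$ in place of $C_1$. The partition function of the resolved conifold is
$$M(Q,y)=\exp\Big(\sum_{k>0}\frac{Q^k}{k\,(2-y^k-y^{-k})}\Big).$$
Expand $\log M(\zeta^me^t,\zeta e^{i\lambda})$ in $\lambda$, remove the $\lambda^{-2}$ term, and exponentiate. Call the result $\mathsf M_m(t)$.

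\begin{Thm}\label{gap}
Continue the coefficients of the $P_n$ along any one path to $q=-\frac1{27}$. There are $H_m\in\CC\{t^{\mathsf c}\}[[\lambda]]$ such that
$$\sum_{n\ge0}\lambda^nP_n\big|_{A_2=A_2^{\mathsf c}}=\sum_{m=0}^{b-1}H_m\,\mathsf M_m(t^{\mathsf c}).$$
\end{Thm}

For $\zeta=1$, this is the gap theorem of \cite{Br}.

\subsection{Plan of the paper}
From Gromov--Witten theory we use only the topological vertex, formula \eqref{gv}, and the genus $0$ mirror theorem.

In Section \ref{cubic}, we prove a cubic identity for three Fourier series formed from $Z$. Section \ref{halphen} describes the surface defined by the identity. In Sections \ref{theta} and \ref{rigid}, we expand at $y=\zeta$ and show that the identity determines the expansion up to three series of constants. Section \ref{conifold} treats the conifold point. The three theorems are proven in Section \ref{proofs}.

Several ideas are borrowed. The Fourier series are dual partition functions in the sense of \cite{NO}, and their role as tau functions and cluster variables was proposed in \cite{BGM,BGT}. The use of fermions on the outer legs of the vertex comes from \cite{ADKMV}. The anomaly equation is read as a change of polarization in \cite{ABK,Wi}, and as modularity of a theta series in \cite{EM}. Halphen surfaces arise from discrete Painlev\'e equations at roots of unity in \cite{CT}.

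\section{The cubic identity}\label{cubic}

\subsection{Statement}
Put $v=-Q$ and $\beta=y^{1/3}$. We write $Z(v)$ for the partition function as a series in $v$. Indices $i$ are taken modulo $3$.

\begin{Prop}\label{ident}
There is a series $W\in\QQ(y^{1/2})[[v]]$ such that
\begin{align*}
x_i&=\sum_{m\equiv i\ (3)}s^mv^{m^2/6}y^{m^3/18}\,Z(vy^m),\\
w_i&=\sum_{m\equiv i\ (3)}s^mv^{m^2/6}y^{m^3/18}\,(vy^m)^{-1/3}\,W(vy^m)
\end{align*}
satisfy
\begin{align}
\beta\,x_{i-1}w_i-w_{i-1}x_i&=(\beta^2-\beta^{-1})\,x_{i+1}^2,\label{quad}\\
w_i\,x_{i-1}x_{i+1}&=\beta^{-1}x_{i-1}^3+x_i^3+\beta\,x_{i+1}^3.\label{cub}
\end{align}
\end{Prop}

\subsection{The vertex}
We may assume $0<y<1$. We use the infinite wedge space \cite{Ok}, with basis $|\nu,n\rangle$ indexed by a partition $\nu$ and a charge $n$. The operators $\sn$, $\sH$, and $\kappa$ have eigenvalues $n$, $|\nu|$, and $\sum_j\nu_j(\nu_j-2j+1)$. The operator $R$ raises the charge by $1$. With $\Gamma_\pm(z)=\exp\sum_{k>0}z^k\alpha_{\pm k}/k$, the fermion fields are
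\begin{align*}
\psi(z)&=R\,z^{\sn+1/2}\,\Gamma_-(z)\Gamma_+(z^{-1})^{-1},\\
\psi^*(z)&=R^{-1}z^{-\sn+1/2}\,\Gamma_-(z)^{-1}\Gamma_+(z^{-1}).
\end{align*}
Set $\Gamma_\pm=\prod_{j\ge0}\Gamma_\pm(y^{j+1/2})$ and $\sV=\Gamma_-\Gamma_+$. The matrix elements of $\sV$ are the sums $\sum_\eta s_{\nu/\eta}s_{\nu'/\eta}$ of skew Schur functions evaluated at $(y^{1/2},y^{3/2},\ldots)$. The topological vertex formula for $K\PP^2$, found in \cite{AKMV} and proven in \cite{LLLZ,Zh}, is
\begin{equation}\label{vertex}
Z(v)=\mathrm{Tr}_{\sn=0}\big(v^{\sH}y^{3\kappa/2}\,\sV\big)^3 .
\end{equation}

Conjugation by $y^{\sH}$ rescales the arguments of $\Gamma_\pm(z)$. Hence
\begin{align*}
\sV^+&:=\Gamma_-\psi(y^{-1/2})\Gamma_+=R\,y^{-(2\sn+1)/4}\,y^{-\sH}\sV y^{\sH},\\
\sV^-&:=\Gamma_-\psi^*(y^{1/2})\Gamma_+=R^{-1}y^{-(2\sn-1)/4}\,y^{\sH}\sV y^{-\sH},\\
\sV^{+-}&:=\Gamma_-\psi(y^{-1/2})\psi^*(y^{1/2})\Gamma_+=\delta^{-1}y^{-\sn}\,\sV'.
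\end{align*}
Here $\delta=y^{-1/2}-y^{1/2}$, and $\sV'$ is independent of the charge. Define $W$ by replacing one of the three factors $\sV$ in \eqref{vertex} by $\sV'$.

\subsection{Proof of Proposition \ref{ident}}
Let $c(m)=s^{m/3}v^{m^2/18}y^{m^3/54}$. The operator
$$\mathsf E=c(3\sn)\,(vy^{3\sn})^{\sH}\,y^{3\kappa/2}$$
is induced by the diagonal one-particle operator with eigenvalues $sy^{1/8}v^jy^{3j^2/2}$, $j\in\ZZ+\frac12$. Write $\langle A,B,C\rangle=\mathrm{Tr}(\mathsf EA\mathsf EB\mathsf EC)$, with the trace taken over all charges. Wick's theorem gives
\begin{multline}\label{wick}
\langle\sV^+,\sV^-,\sV^{+-}\rangle\langle\sV,\sV,\sV\rangle
=\langle\sV^+,\sV^-,\sV\rangle\langle\sV,\sV,\sV^{+-}\rangle\\
+\langle\sV^+,\sV,\sV^-\rangle\langle\sV,\sV^-,\sV^+\rangle .
\end{multline}
To justify its use in the trace, mark the four inserted fields by odd variables. The matrix elements of each factor are then the coefficients of a Gaussian Berezin kernel. Modulo any power of $v$, only finitely many fermion modes occur on each edge $\mathsf E$. The trace is thus a finite Gaussian Berezin integral, and is Gaussian in the marking variables.

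In $\langle\sV^+,\sV^-,\sV\rangle$, the three edges have charges $n,n-1,n$. After the operators $y^{\pm\sH}$ are absorbed, each edge carries $(vy^m)^{\sH}y^{3\kappa/2}$ with $m=3n-1$. The scalar factor is
$$c(m+1)^2\,c(m-2)\,y^{1/2-n}=v^{1/3}y^{1/18}\,c(m)^3 .$$
The other traces are computed in the same way:
\begin{gather*}
\langle\sV,\sV,\sV\rangle=x_0,\qquad
\langle\sV^+,\sV^-,\sV\rangle=v^{1/3}y^{1/18}x_{-1},\\
\langle\sV^+,\sV,\sV^-\rangle=\langle\sV,\sV^-,\sV^+\rangle=v^{1/3}y^{-1/18}x_1,\\
\langle\sV,\sV,\sV^{+-}\rangle=\delta^{-1}v^{1/3}w_0,\qquad
\langle\sV^+,\sV^-,\sV^{+-}\rangle=\delta^{-1}v^{2/3}y^{-5/18}w_{-1}.
\end{gather*}
So \eqref{wick} is \eqref{quad} for $i=0$. The substitution $(v,s)\mapsto(vy,sv^{1/3}y^{1/6})$ raises all indices by $1$, up to a common factor, and gives the other two cases. The three equations \eqref{quad} are linear in the $w_i$. Since $\beta^3\ne1$, they have a unique solution, which is \eqref{cub}. \qed

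\section{Halphen surfaces}\label{halphen}

\subsection{The surface}
Let $\widehat U_\beta\subset(\CC^3\setminus0)\times\CC^3$ be defined by \eqref{quad} and \eqref{cub}, and let $U_\beta=\widehat U_\beta/\CC^*$. Let $S_\beta$ be the blow-up of $\PP^2$ at the nine points
$$x_i=0,\qquad x_{i+1}^3+\beta x_{i+2}^3=0 .$$
Denote by $B\in|-K_{S_\beta}|$ the strict transform of the coordinate triangle.

On $\widehat U_\beta$, at most one $x_i$ vanishes. Where $x_1x_2\ne0$, the equations eliminate $w_0$ and $w_2$ and leave the smooth hypersurface \eqref{cub} with $i=1$. This is a chart of the blow-up. Hence
$$U_\beta=S_\beta\setminus B,$$
and $\widehat U_\beta$ is the $\CC^*$-bundle associated to $\cO(-1)$. Both form smooth families over $\beta\in\CC^*$. The form
$$\omega=d\log(x_1/x_0)\wedge d\log(x_2/x_0)$$
is regular and nowhere zero on $U_\beta$.

Cyclic permutations of the $x_i$ and rescalings by cube roots of unity generate a finite group $\widehat\sG$, which acts linearly on $\widehat U_\beta$. Its image $\sG\subset \mathrm{PGL}_3$ preserves $\omega$ and is nonabelian of order $27$ and exponent $3$. The center of $\sG$ is generated by $\sk=\mathrm{diag}(1,e^{2\pi i/3},e^{4\pi i/3})$, which acts freely on $U_\beta$.

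\subsection{The pencil}
Fix a logarithm of $\zeta$. When $\beta=\zeta^{1/3}$, we omit the subscript $\beta$.

\begin{Lemma}\label{pencil}
The system $|bB|$ defines an elliptic fibration $S\to\PP^1$. A subgroup $\mathsf K\cong(\ZZ/3)^2$ of $\sG$, containing $\sk$, acts by translations on the smooth fibers and identifies the base with the modular curve $X(3)$. Apart from $bB$, the singular fibers are three reduced fibers of type $I_3$. The element $\sk$ permutes the components of each of them cyclically.
\end{Lemma}

\begin{proof}
A trivialization of $\cO_B(nB)$ consists of nonzero multiples of the forms $(x_{i+1}^3+\beta x_{i+2}^3)^n$ on the lines $x_i=0$ which agree at the vertices. One exists exactly when $\beta^{3n}=1$. Thus $\cO_B(B)$ has order $b$. The restriction sequences give $h^0(nB)=1$ for $0\le n<b$ and $h^0(bB)=2$. So $S$ is a Halphen surface of index $b$: the pencil $|bB|$ is a relatively minimal elliptic fibration, and no fiber other than $bB$ is multiple \cite[Section 2]{CD}.

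The group $\sG$ acts on the base and fixes a point, so it acts through a cyclic group of order at most $3$. The kernel $\mathsf K$ preserves $\omega$ and therefore acts on the fibers by translations. It follows that $\mathsf K\cong(\ZZ/3)^2$ and $\sk\in\mathsf K$.

We obtain a map $\PP^1\to X(3)$. It is not constant, since $j$ has a pole at $bB$. The degree of $j$ is at most the Euler number $12$ of $S$, and $X(3)\to X(1)$ has degree $12$. So the map is an isomorphism. The four triple poles of $j$ account for the whole Euler number, which determines the singular fibers. Finally, $\sk$ acts freely on $U$ and cannot preserve a smooth rational curve there.
\end{proof}

\section{Theta series}\label{theta}

\subsection{Genus 0}
Put $t=\log v$ and $N=3b$. Define $\tau$ by
$$2\pi i\tau=bt+\pi i(b+1)-3\,\pa_T^2\cF_0(Q^b).$$
We use the following standard consequences of the genus $0$ mirror theorem \cite{ASYZ,CI}.
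\begin{enumerate}
\item[$\bullet$] $q(\tau)$ is a Hauptmodul for $\Gamma_1(3)$. It takes the values $0,-\frac1{27},\infty$ at the cusp $i\infty$, the cusp $0$, and the elliptic points.
\item[$\bullet$] $C_1$ is modular of weight $1$, with simple zeros at the elliptic points and no others. The function $C_1^2A_2$ is holomorphic on the upper half-plane $\HH$.
\item[$\bullet$] $dT/d\tau=2\pi i\,C_1^3/L^3$ is holomorphic and nowhere zero on $\HH$.
\item[$\bullet$] $\tau C_1=C^{\mathsf c}$ near the cusp $0$.
\end{enumerate}
A prime will denote $\pa_t=b\,\pa_T$. Choose a function $G$ on $\HH$ with
$$G''=\frac{2\pi i\tau}{N},\qquad\text{so that}\qquad G'''=\frac{L^3}{3C_1^3}.$$
A \emph{period} is a linear combination of $1$, $t$, and $G'$. The group $\Gamma_1(3)$ acts on the periods. It is generated by
$$\gamma_\infty\tau=\tau+1,\qquad\gamma_0\tau=\frac{\tau}{1-3\tau},\qquad\text{with }(\gamma_0\gamma_\infty)^3=1,$$
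and both generators act unipotently.

\subsection{Definitions}
Let $(\sigma,\mu)\in\CC^2$ and $z=\sigma+\mu\tau$. A \emph{characteristic} is a pair consisting of $m_0\in\QQ/\ZZ$ and a root of unity $\chi$. A \emph{theta series} with this characteristic is a function
\begin{equation}\label{thetadef}
\Theta=e^{\pi iN\mu z}\sum_{m\in m_0+\ZZ}e^{2\pi imz+\pi i\tau m^2/N}\,f_m(m+N\mu),
\end{equation}
where $f_m\in\CC[r]$ and $f_{m+N}=\chi f_m$. We identify $\Theta$ with $f=(f_m)$. Under translation of $(\sigma,\mu)$ by $\ZZ^2$, it is multiplied by a factor independent of $f$.

If the $f_m$ are constant, we call $\Theta$ a \emph{theta function}. Theta functions are the sections of a line bundle of degree $N$ on $E_\tau=\CC/(\ZZ+\tau\ZZ)$. The operators
$$\bfm=\frac{\pa_\sigma}{2\pi i}+\frac{N\mu}{2},\qquad \bp=\frac{\pa_\mu}{N}-\pi i\sigma,\qquad\ba=\bp-G''\bfm$$
act on $f$ by $\bfm=r$ and $\ba=\pa_r$.

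Set $\hbar=i\lambda$ and $\beta=\zeta^{1/3}e^{\hbar/3}$. A \emph{solution} is a series $\Theta=(x,w)=\sum_{n\ge0}\hbar^n\Theta_n$ of $\CC^6$-valued theta series, of one characteristic, which satisfies \eqref{quad} and \eqref{cub}. Since the equations are homogeneous, solutions may be translated in $(\sigma,\mu)$ and multiplied by a common factor, as long as the form \eqref{thetadef} is kept. In particular, solutions are preserved by
\begin{equation}\label{heis}
f(r)\mapsto e^{c_0+c_1r}f(r+c_2),\qquad c_0,c_2\in\CC[[\hbar]],\quad c_1\in\hbar\,\CC[[\hbar]].
\end{equation}

A family of solutions depending on $\tau$ is \emph{flat} if it is annihilated by
$$\nabla=\hbar\,\pa_t-\ba,$$
where $\pa_t$ is taken at fixed $(\sigma,\mu)$. On $f$, we have $\nabla=\hbar\pa_t+\frac\hbar2G'''r^2-\pa_r$. Flatness is therefore equivalent to
\begin{equation}\label{flat}
f_m(r)=\exp\Big(\sum_{k\ge3}\hbar^{k-2}G^{(k)}(t)\frac{r^k}{k!}\Big)\,a_m(t+\hbar r),\qquad a_m=f_m(0).
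\end{equation}
Put $\Psi_m=e^{G/\hbar^2}a_m$. At $\mu=0$, the $m$-th Fourier term of a flat solution is
\begin{equation}\label{fourier}
\Theta^{[m]}=e^{2\pi im\sigma}\,e^{-G/\hbar^2-mG'/\hbar}\,\Psi_m(t+m\hbar).
\end{equation}

\subsection{Symmetries}\label{symm}
Flat solutions are preserved by the following operations. The second and third may change the characteristic.
\begin{enumerate}
\item[(a)] The group $\widehat\sG$.
\item[(b)] The \emph{torsion translations}
$$\Theta\mapsto e^{\pi iN(\mu_0\sigma-\sigma_0\mu)}\Theta(\sigma+\sigma_0,\mu+\mu_0),\qquad(\sigma_0,\mu_0)\in\QQ^2.$$
They commute with $\bfm$ and $\bp$.
\item[(c)] Pull-back by $\Gamma_1(3)$, acting on $\tau$ as usual and linearly on $(\sigma,\mu)$ so that $z\mapsto z/(c\tau+d)$.
\item[(d)] The operators $e^{\widehat h}$, where $h=h_0+h_1t+h_2G'$ is a period with coefficients in $\CC[[\hbar]]$ and
$$\widehat h=h+\hbar\,(h_1\bfm+h_2\bp).$$
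\end{enumerate}
For (c), the classical transformation formula shows that theta functions transform by $(c\tau+d)^{1/2}$ times constant matrices. These matrices are $\pm1$ on a subgroup of finite index. The span of $\bfm$ and $\bp$ is preserved, and $\ba\,dt$ is invariant.

For (d), $\widehat h$ is the unique operator of the displayed form with scalar part $h$ which commutes with $\nabla$. So (c) acts on (d) through its action on periods. On $\Psi_m$, the operator $\widehat h$ acts as $h_0+h_1t+h_2\hbar^2\pa_t$.

The same transformation formula applies to $\tau\mapsto-1/\tau$. The definitions above keep their form when $\tau,t,C_1,A_2$ are replaced by $-1/\tau,t^{\mathsf c},C^{\mathsf c},A_2^{\mathsf c}$. We call this the \emph{conifold frame}.

\subsection{The solution attached to $Z$}
By \eqref{expn},
$$\mathcal U(v)=\exp\big(\cF_0(Q^b)/b^3\hbar^2\big)\,Z(v)\big|_{y=\zeta e^\hbar}$$
lies in $1+v\,\CC[[v,\hbar]]$. In Proposition \ref{ident}, substitute
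$$s=e^{2\pi i\sigma}\exp\big(\pa_T\cF_0(Q^b)/b^2\hbar\big)$$
and multiply $(x,w)$ by $\exp(\cF_0(Q^b)/b^3\hbar^2)$. Then $x_i$ becomes the restriction to $\mu=0$ of \eqref{thetadef}. It is supported on $m\equiv i$, and $f$ is given by \eqref{flat} with
\begin{equation}\label{am}
a_m=e^{-\pi i(b+1)m^2/2N}\,\zeta^{m^3/18}\,\mathcal U(\zeta^mv).
\end{equation}
Under $m\mapsto m+N$, each of the two phases changes by a constant times $(-1)^{(b+1)m}$. Hence $a_{m+N}=\chi a_m$ for a root of unity $\chi$.

The leading coefficient in $v$ of each $x_i$ is a monomial in $e^{2\pi i\sigma}$ times a unit of $\CC[[\hbar]]$. By \eqref{cub}, the $w_i$ contain no negative powers of $\hbar$. They are therefore of the same form, with the same characteristic.

By quasi-periodicity, \eqref{quad} and \eqref{cub} hold for all $\mu\in\ZZ$. After removal of the prefactor in \eqref{thetadef}, their Fourier coefficients in $z$ are polynomial in $\mu$ at each order in $\hbar$. So they hold for all $\mu$. We have constructed a flat solution $\Theta^Z$. For the moment, its coefficients are only formal series in $v^{1/3}$.

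\section{Rigidity}\label{rigid}

\subsection{The leading term}
Call a $\CC^6$-valued theta function \emph{admissible} if it takes values in $\widehat U$ and the induced map $E_\tau\to U$ intertwines $z\mapsto z+\frac13$ with $\sk$.

\begin{Lemma}\label{sheets}
An admissible theta function maps $E_\tau$ isomorphically onto a smooth fiber. For each characteristic, the admissible theta functions modulo scalars form a finite unramified covering of $\HH$. Any two sheets, of any characteristics, differ by an element of $\widehat\sG$ and a torsion translation.
\end{Lemma}

\begin{proof}
The image of $E_\tau$ is a complete irreducible $\sk$-invariant curve in $U$. By Lemma \ref{pencil}, it is a smooth fiber. The bundle $\cO(1)$ has degree $3b$ on both the fiber and $E_\tau$, so the map is an isomorphism.

The map identifies $\mathsf K$ with $E_\tau[3]$. Three identifications are compatible with $\sk\mapsto\frac13$ and with the Weil pairing, and $\sG/\mathsf K$ permutes them transitively. Each determines the fiber, and determines the isomorphism up to translation. Prescribing the pull-back of $\cO(1)$ leaves a torsor under $E_\tau[N]$. A change of characteristic is effected by a torsion translation.
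\end{proof}

\begin{Lemma}\label{tangent}
Let $\Theta_0$ be a local section of a sheet. At each $\tau$, the theta series tangent to $\widehat U$ along $\Theta_0$ form a space with basis $\Theta_0,\ \bfm\Theta_0,\ \pa_\tau\Theta_0$.
\end{Lemma}

\begin{proof}
The three series are tangent. Their top terms in $r$ are nonzero multiples of $\Theta_0$, $\bfm\Theta_0$, and $\bfm^2\Theta_0$, so they are independent.

Let $\cA=T\widehat U/\CC^*$. The restriction of $\cA$ to a smooth fiber is filtered by three trivial line bundles: the Euler direction, the tangent bundle, and the normal bundle. A tangent theta series gives a $\ZZ^2$-periodic section of the pull-back of $\cA$ which is polynomial in $\mu$ at fixed $z$.

It suffices to show that a periodic function $\sum_{j\le d}g_j(z)\mu^j$ with entire coefficients is constant. The top coefficient $g_d$ is elliptic, hence constant. If $d>0$, then $g_{d-1}$ has period $1$ and $g_{d-1}(z+\tau)=g_{d-1}(z)-d\,g_d$. This forces $g_d=0$.
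\end{proof}

Let $\ell$ be a linear form in the components of $(f_m)$ with $\ell(\Theta_0)=1$. A solution with leading term $\Theta_0$ is \emph{normalized} if $\ell(f)=1+O(r^3)$. By Lemma \ref{tangent} and induction on the order in $\hbar$, there is at most one normalized solution at each $\tau$.

By \eqref{flat}, a flat solution satisfies
\begin{equation}\label{top}
\Theta_1=\tfrac16G'''\,\bfm^3\Theta_0+\text{terms of lower degree in }r.
\end{equation}
Since $G'''\ne0$, a solution with property \eqref{top} is normalized by a unique transformation \eqref{heis}. Indeed, $c_2$ removes the $r^2$ term of $\log\ell(f)$, and then $c_0$ and $c_1$ remove the lower terms. Moreover, $\Theta$, $\bfm\Theta$, and $\hbar^{-1}\ba\Theta$ reduce modulo $\hbar$ to a basis of the space in Lemma \ref{tangent}. They are therefore a basis over $\CC[[\hbar]]$ of the series tangent to $\widehat U_\beta$ along $\Theta$.

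\subsection{Higher terms}

\begin{Prop}\label{torsor}
The coefficients of $\Theta^Z$ converge and extend holomorphically to $\HH$, and $\Theta_0^Z$ is a nowhere vanishing section of a sheet. Every flat solution on $\HH$ whose leading term is such a section of the same sheet equals $e^{\widehat h}\Theta^Z$ for some $h$.
\end{Prop}

\begin{proof}
Let $\mathcal R$ be the ring of holomorphic functions on $\HH$ which have an integral period and are meromorphic at $i\infty$. Comparing Fourier coefficients turns \eqref{quad} and \eqref{cub} into polynomial equations over $\mathcal R$ for the coefficients of $f$.

By Artin approximation \cite{Ar}, $\Theta^Z_0$ is approximated to any order in $v$ by convergent solutions with the same supports. In these, the $m$-th term of $x$ has size $|e^{2\pi imz}v^{m^2/6}|$, by \eqref{am}. For small $v$, the largest term dominates the $x_i$ in which it occurs. So $x$ never vanishes, and the approximations are admissible.

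There are finitely many sheets, so $\Theta_0^Z$ is a formal multiple of a section $\overline\Theta_0$ of one of them. That sheet is periodic and meromorphic at $i\infty$. Working on the unit disc, we can choose $\overline\Theta_0$ and $\ell$ over $\mathcal R$ with $\ell(\overline\Theta_0)=1$ and $\ell(\Theta^Z_0)$ a formal unit.

Let $\overline\Theta$ be the normalization of $\Theta^Z$. Suppose its terms of order less than $n$ are defined over $\mathcal R$. Then the finitely many coefficients of $\overline\Theta_n$ satisfy a linear system over $\mathcal R$. By Lemma \ref{tangent}, the system is injective at every point of $\HH$. By Cramer's rule, $\overline\Theta_n$ is defined over $\mathcal R$. Property \eqref{top} holds for $\overline\Theta$ on all of $\HH$ by analytic continuation.

Since $\nabla\overline\Theta$ is tangent, we have $\nabla\overline\Theta=(e_0+e_1\bfm+e_2\ba)\overline\Theta$ with $e_j\in\mathcal R((\hbar))$. Now let the $c_j$ in \eqref{heis} depend on $t$. The transform of $\overline\Theta$ is flat exactly when
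\begin{gather}\label{ode}
\begin{gathered}
\hbar c_2'=-e_2,\qquad \hbar c_1'=\hbar G'''c_2-e_1,\\
\hbar c_0'=c_1+\hbar c_1'c_2-\tfrac\hbar2G'''c_2^2-e_0 .
\end{gathered}
\end{gather}
These equations are solved by successive integration. So the formal $c_j$ which produce $\Theta^Z$ converge and extend to $\HH$.

Two flat solutions on the same sheet have the same normalization, and hence differ by \eqref{heis}. Then \eqref{ode} holds with $e_j=0$. Thus $c_2$ is constant and $c_1-c_2G''$ is constant. As $c_1\equiv0$ modulo $\hbar$, we find
$$c_2=\hbar h_2,\qquad c_1=\hbar h',\qquad c_0=h+\tfrac12\hbar^2h_2h'$$
for a period $h$. This transformation is $e^{\widehat h}$.
\end{proof}

\subsection{The modular group}
Let $\mathcal S$ be the set of solutions $e^{\widehat h}\Theta^Z$. In the group generated by the operations (a), (b), and (c), let $\widetilde\Gamma$ be the stabilizer of the sheet of $\Theta_0^Z$. By Proposition \ref{torsor}, it acts on $\mathcal S$. By Lemma \ref{sheets}, it surjects onto $\Gamma_1(3)$. The elements of the kernel have finite order. Below, $\CC^*$ denotes the scalars independent of $\hbar$.

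\begin{Lemma}\label{unip}
Suppose $\gamma\in\widetilde\Gamma$ acts unipotently on the periods. If a positive power of $\gamma$ fixes a point of $\mathcal S/\CC^*$, then so does $\gamma$.
\end{Lemma}

\begin{proof}
Write $\gamma\Theta=e^{\widehat h}\Theta$, with $h$ taken modulo $\CC$. If $\gamma^n$ fixes the point, the lowest nonzero coefficient of $h$ is annihilated by $1+\gamma+\cdots+\gamma^{n-1}$. This operator is invertible.
\end{proof}

It follows that $\Gamma_1(3)$ acts on $\mathcal S/\CC^*$ and that $\gamma_\infty$ fixes $\Theta^Z$.

\section{The conifold point}\label{conifold}

\subsection{Overview}
In this section we work in the conifold frame and write $\tau,t$ for $-1/\tau,t^{\mathsf c}$. Both $t$ and $e^{2\pi i\tau/3}$ are local coordinates at $q=-\frac1{27}$. A series is \emph{regular} if it lies in $\CC\{t\}[[\hbar]]$.

\begin{Prop}\label{local}
There is $\Theta^{\mathsf c}\in\mathcal S$ for which, after a torsion translation, the index $m$ is integral and every $a_m/\mathsf M_m(t)$ is regular. The element $\gamma_0$ fixes $\Theta^{\mathsf c}$ in $\mathcal S/\CC^*$.
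\end{Prop}

We will extend the circle action which defines the Fourier expansion across the singular fiber, and then compute the Fourier terms at a node.

\subsection{The circle action}
As $v\to0$, the curves given by $\Theta_0^Z$ approach the point $(1:0:0)\in B$. So the cusp $0$ corresponds to one of the three $I_3$ fibers in $U$. Let $\mathcal N\subset U$ be the preimage of a small disc around it. Then $Y=\mathcal N/\langle\sk\rangle$ has a single singular fiber $F$, which is irreducible and nodal. The bundle $\cO(1)$ descends to $Y$ with degree $b$ on the fibers. Let $Y^*=Y\setminus F$. The family $U_\beta$ gives thickenings $Y_\hbar$ and $Y^*_\hbar$ over $\CC[[\hbar]]$.

Fix $\Theta\in\mathcal S$. The map $(\tau,\sigma,\mu,\varphi)\mapsto e^\varphi\Theta$ to $\widehat U_\beta$ is a submersion modulo $\hbar$. We regard first order operators as vector fields on its source, with $1$ corresponding to the Euler field $\pa_\varphi$. The fibers of the map are then tangent to $\nabla$. The operator and the function
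$$\xi=\pa_\sigma-\pi iN\mu,\qquad\tilde t=t+N\hbar\mu$$
commute with $\nabla$, so they descend locally to the target. We have $\xi\,\Theta^{[m]}=2\pi im\,\Theta^{[m]}$.

Lattice translations, $\sk$, the lifts of $\gamma_0$, and the operators $e^{\widehat h}$ preserve $d\tilde t$. They change $\xi$ only by constants independent of $\hbar$. Therefore $d\tilde t$ is a well defined $1$-form on $Y_\hbar^*$, and $\xi$ is a well defined section of $\cA/\CC$ there.

\begin{Lemma}\label{extend}
Both $\xi$ and $d\tilde t$ extend to $Y_\hbar$.
\end{Lemma}

\begin{proof}
First work modulo $\hbar$. By the local model of an $I_3$ fiber \cite[Chapter V]{BHPV}, $\pa_z$ extends and generates a circle action with weights $\pm1$ at the nodes. Near a point of the singular fiber, trivialize $\cO(1)$ by a nonvanishing $x_i$. Up to a bounded constant, $\xi x_i/x_i$ is the sum of $(\vartheta'/\vartheta)(z-z_j)$ over the zeros $z_j$ of $x_i$, where $\vartheta$ is the odd Jacobi theta function. This sum is bounded near the point. So $\xi$ extends modulo $\hbar$.

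We claim $h^0(\cA|_F)=1$. The normalization of $F$ has normal bundle $\cO(-2)$. A section of $TY|_F$ is thus tangent to $F$, and vanishes at the node. So it is a multiple of $\pa_z$. A lift of $\pa_z$ to a line bundle of degree $b\ne0$ has different weights at the two preimages of the node. Hence only the multiples of the Euler field remain, which proves the claim.

Shrink the disc. By semicontinuity and Grauert's theorem, the direct image of $\cA$ is generated by the Euler field, and the first higher direct image is locally free. In particular,
$$H^1(Y,\cA)\to H^1(Y^*,\cA)$$
is injective.

Suppose $\xi$ extends modulo $\hbar^n$, with $n\ge1$. The obstruction to lifting the extension to the next order lies in $H^1(Y,\cA)$ and vanishes on $Y^*$. So a lift exists. It differs from $\xi$ by $\hbar^ng(t)$ times the Euler field, with $g$ holomorphic on the punctured disc. The time $1$ flow of $\xi$ is multiplication by a constant. That of the lift is holomorphic on $Y$, and equals a constant times $1+\hbar^ng(t)$. So $g$ is holomorphic at $0$, and $\xi$ extends modulo $\hbar^{n+1}$.

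Since $\xi\tilde t=0$, we have $d\tilde t=c\,\iota_\xi\omega$ for a function $c$ on $Y^*_\hbar$. The pull-back of $c$ is $\ZZ^2$-periodic and satisfies
$$N\hbar\,\pa_tc=(\pa_\mu-\tau\pa_\sigma)\,c .$$
Its mean over $[0,1]^2$ is therefore independent of $t$. After subtraction of the mean, a lowest nonzero coefficient would be a holomorphic function on $E_\tau$ of mean zero. Hence $c\in\CC[[\hbar]]$, and $d\tilde t$ extends.
\end{proof}

\subsection{Proof of Proposition \ref{local}}
Choose a node of the $I_3$ fiber and an $x_i$ which does not vanish there. By $\sk$-symmetry, $x_i$ vanishes at none of the nodes. After a torsion translation, the Fourier term of $x_i$ which is nonzero at the chosen node is $x_i^{[0]}$. Let $\Phi$ be the $x_i$-component of $\Psi_0$. In the conifold frame, translation by $\sk$ shifts $m$ by $b$. So each component of $\Psi_{m+b}$ is a constant multiple, independent of $m$, of the same component of $\Psi_m$.

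By Lemma \ref{extend} and averaging, there are coordinates $u_\pm$ of weights $\pm1$ on the thickened neighborhood of the node. The invariant functions are the regular series in $\tilde t$, and
$$u_+u_-=(\tilde t-t_0)\cdot\text{unit},\qquad t_0\in\hbar\,\CC[[\hbar]].$$
For $m\ge0$, the ratio $\Theta^{[\pm m]}/x_i^{[0]}$ is $u_\pm^m$ times an invariant function. On each of the two adjacent components, $x_i$ is a polynomial of degree exactly $b$. Hence $x_i^{[\pm b]}/x_i^{[0]}$ is $u_\pm^b$ times a unit. At $\mu=0$ we have $\tilde t=t$, and \eqref{fourier} gives
\begin{gather}
\frac{\Phi(t+b\hbar)\,\Phi(t-b\hbar)}{\Phi(t)^2}=(t-t_0)^b\cdot\text{regular unit},\label{diff1}\\
\Psi_m(t+m\hbar)=\Phi(t)^{1-m/b}\,\Phi(t+b\hbar)^{m/b}\cdot\text{regular}\label{diff2}
\end{gather}
for $0\le m\le b$.

The logarithm of the left side of \eqref{diff1} is $b^2G''+O(\hbar^2)$. Thus $t_0\in\hbar^2\CC[[\hbar]]$, and translation of $t$ by $t_0$ is one of the operators $e^{\widehat h}$. Applying it to $\Theta$, we obtain $\Theta^{\mathsf c}\in\mathcal S$ with $t_0=0$.

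The resolved conifold satisfies
$$M(Qy,y)\,M(Qy^{-1},y)=(1-Q)\,M(Q,y)^2 .$$
Moreover, $1-y^me^t$ is a regular unit for $0<|m|<b$. So the series $M(\zeta^me^t,y)$ also satisfy \eqref{diff1} and \eqref{diff2}, with $t_0=0$ and with units in \eqref{diff2}.

The second difference operator in \eqref{diff1} is $b^2\hbar^2\pa_t^2$ times an invertible series in $\hbar\pa_t$. Hence $\Phi/M(e^t,y)$ is $e^{g/\hbar^2}$ times a regular unit, with $g\in\CC\{t\}$. By \eqref{diff2}, each $\Psi_m/M(\zeta^me^t,y)$ is $e^{g/\hbar^2}$ times a regular series. This is the first assertion.

Inverting the difference operator on $b\log t$, and then using \eqref{diff2}, we also find
\begin{equation}\label{expo}
\mathsf M_m(t)\in t^{-\frac b{12}+\frac{m(b-m)}{2b}}\sum_{n\ge0}\hbar^n\,t^{-n}\,\CC\{t\},\qquad0\le m\le b,
\end{equation}
where the coefficient for $n=0$ is a unit. The exponents are rational, so a power of $\gamma_0$ fixes $\Theta^{\mathsf c}$. Lemma \ref{unip} completes the proof. \qed

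\section{Holomorphic anomaly at roots of unity}\label{proofs}

\subsection{The invariant solution}
We return to the original frame. The periods $1,t,t^{\mathsf c}$ form a basis. So there are $\alpha,\alpha_0,\alpha_1\in\CC[[\hbar]]$ with
$$\Theta^\natural:=e^{-\alpha\widehat t}\,\Theta^Z=e^{\alpha_0}e^{\alpha_1\widehat{t^{\mathsf c}}}\,\Theta^{\mathsf c}.$$
In the original frame, $\Theta^\natural$ is obtained by multiplying \eqref{am} by $v^{-\alpha}$. In the conifold frame, it has the properties stated in Proposition \ref{local}.

\begin{Prop}\label{inv}
We have $\alpha=\frac1{12}$. The group $\widetilde\Gamma$ multiplies $\Theta^\natural$ by roots of unity, and a subgroup of finite index in $\Gamma_1(3)$ fixes $\Theta^\natural$.
\end{Prop}

\begin{proof}
Modulo $\CC^*$, the element $\gamma_0$ fixes $\Theta^\natural$, and $\gamma_\infty$ multiplies it by $e^{-2\pi i\alpha/b}$. The relation $(\gamma_0\gamma_\infty)^3=1$ shows that $\alpha$ is independent of $\hbar$. So $\widetilde\Gamma$ acts on $\Theta^\natural$ by a character.

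A lift of $\gamma_0$ has a power in common with $\gamma_0$, so it acts by a root of unity. The same holds for the kernel of $\widetilde\Gamma\to\Gamma_1(3)$. By the relation, it then holds for all of $\widetilde\Gamma$. In particular, $\alpha\in\QQ$. The stabilizer of the sheet in $\Gamma_1(3)$ has finite index and is finitely generated. This proves everything except the value of $\alpha$.

Let $(x,w)=\Theta_0^\natural$, and restrict to real $(\sigma,\mu)$. Then $|x_i|$ is the norm of a holomorphic section on the universal curve over $\HH$. The curvature form $\Omega$ of the metric is a constant multiple of $d\sigma\wedge d\mu$. For $i\ne j$, consider the logarithmic norm of the Deligne pairing \cite{De},
$$\mathsf h(\tau)=\sum_{p\in\operatorname{div}x_i}\log|x_j(p)|+N\int_{[0,1]^2}\log|x_i|\,d\sigma\,d\mu .$$
It is symmetric in $i,j$ by Green's formula. Since $|x_1|=|x_2|$ where $x_0=0$, and cyclically, it is independent of the pair. So $\mathsf h$ is invariant under $\Gamma_1(3)$. The divisors of $x_i$ and $x_j$ are disjoint, and $\Omega^2=0$. By the Poincar\'e--Lelong formula, $\mathsf h$ is harmonic.

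Near a cusp, Jensen's formula shows that the mean of $\log|x_i|$ over $\sigma$ is the logarithm of the largest Fourier term, up to a bounded error. Put $r=m+N\mu$.

As $v\to0$, the terms have size $|v|^{r^2/6-\alpha}$. The largest term of $x_0$ has $|r|\le\frac32$, so the mean exponent is $\frac18-\alpha$. At the $N$ zeros of $x_0$, a single term dominates $x_1$, with $|r|\to\frac12$ and exponent $\frac1{24}-\alpha$. Thus
$$\mathsf h=N\big(\tfrac16-2\alpha\big)\log|v|+O(1).$$

At the conifold, choose $x_i$ and $x_j$ nonzero at the nodes. By \eqref{expo}, the largest terms have $m\in b\ZZ$ and size $|t^{\mathsf c}|^{r^2/2b-b/12}$ with $|r|\le\frac b2$. The mean exponent is $-\frac b{24}$. The zeros of $x_i$ tend to smooth points of the fiber, where $x_j\ne0$ and $|r|=\frac b2$. There the exponent is $+\frac b{24}$. So $\mathsf h$ is bounded near the conifold.

We conclude that $\mathsf h$ is harmonic on the $q$-sphere minus $q=0$, and is a multiple of $\log|q|$ plus a bounded function near $q=0$. The multiple must vanish, so $\alpha=\frac1{12}$.
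\end{proof}

\subsection{Proof of Theorem \ref{fg}}
The operator $\mathbf A=(\DD t)\,\ba$ is invariant under $\Gamma_1(3)$. Differentiating its coefficients gives the invariant operator
$$\DD\mathbf A=X\mathbf A-\frac{L^3}{3b^2C_1}\,\bfm .$$
Hence
\begin{equation}\label{Bop}
\mathbf B:=\frac{\bfm}{C_1}-b\,C_1A_2\,\ba=-\frac{b^2}{L^3}\Big(3\,\DD\mathbf A+\big(1-\tfrac12L^3\big)\mathbf A\Big)
\end{equation}
is invariant. Let $\theta_m$, for $0\le m<N$, be the standard basis of theta functions. Write
\begin{equation}\label{pm}
\Theta^\natural=\sum_mp_m(\mathbf B)\,C_1^{-1/2}\theta_m,
\end{equation}
where each $p_m(\rho)$ is a series in $\hbar$ with coefficients polynomial in $\rho$. In the variable $\rho=r/C_1$, we have $\mathbf B=\rho-bA_2\pa_\rho$. Therefore
\begin{equation}\label{heat}
C_1^{1/2}f_m(C_1\rho)=\exp\big(-\tfrac b2A_2\,\pa_\rho^2\big)\,p_m(\rho).
\end{equation}

The functions $C_1^{-1/2}\theta_m$ transform by constant matrices. By Proposition \ref{inv}, the monodromy of the vector $(p_m)$ over $\PP^1\setminus\{0,-\frac1{27},\infty\}$ is given by a finite group of constant matrices. It is enough to bound this vector on one branch at each of the three points. We do so by inverting \eqref{heat}.
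\begin{enumerate}
\item[$\bullet$] At $q=0$, the $x$-components of $f$ are $O(v^{-1/12})$.
\item[$\bullet$] At $q=\infty$, both $f$ and $C_1^2A_2$ are holomorphic in $\tau$, and $C_1=O(q^{-1/3})$.
\item[$\bullet$] At $q=-\frac1{27}$, we use \eqref{heat} in the conifold frame. By \eqref{Bop}, the operator $\mathbf B$ is the same in both frames, so $(p_m)$ changes only by a constant matrix. The function $C^{\mathsf c}$ is a unit, $A_2^{\mathsf c}$ is holomorphic, and $G'''$ has a simple pole. By \eqref{flat} and \eqref{expo}, the $\hbar^n$ term of $f$ is $O((t^{\mathsf c})^{-n-b/12})$.
\end{enumerate}
So the coefficients of the $x$-components of the $p_m$ are algebraic. They generate a finite extension $\KK_\zeta$ of $\CC(q)$ and obey the bounds in (iv).

From now on, $f$, $a$, and $p$ denote the $x_0$-components with $m=0$. Then $a=v^{-1/12}\mathcal U(v)$. Up to a constant factor, the series \eqref{Pn} equals
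\begin{equation}\label{final}
C_1^{1/2}a=\Big[\exp\big(-\tfrac b2A_2\,\pa_\rho^2\big)\,p\Big]_{\rho=0}.
\end{equation}
By \eqref{flat}, the $\hbar^n$ term of $p$ has degree at most $3n$. So $P_n\in\KK_\zeta[A_2]$ has degree at most $3n/2$, and (iv) holds. Taking logarithms gives (i) and (ii).

The ring $\KK_\zeta[A_2]=\KK_\zeta[X]$ is closed under $\DD$, by the relation
$$\DD X=-X^2+(L^3-1)X+\tfrac29(L^3-1)$$
of \cite{LP}. Since $\pa_T=C_1^{-1}\DD$ and $\DD\cF_1^\zeta=\DD P_0/P_0-X/2$, we obtain (iii). \qed

\subsection{Proof of Theorem \ref{hae}}
Differentiate \eqref{final} with respect to $A_2$. By \eqref{heat} and \eqref{flat},
$$\frac{\pa}{\pa A_2}\big(C_1^{1/2}a\big)=-\frac b2\,C_1^{5/2}\,\pa_r^2f(0)=-\frac{b\hbar^2}{2}\,C_1^{5/2}\,\pa_t^2a .$$
We have $\hbar^2=-\lambda^2$ and $\pa_t=b\,\pa_T$. Divide by $C_1^{5/2}a$ and take the coefficient of $\lambda^{2g-2}$. \qed

\subsection{Proof of Theorem \ref{gap}}
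Every branch of $p$ is a constant linear combination of the components of the $p_m$ in the conifold frame. Substitute $A_2^{\mathsf c}$ for $A_2$ in \eqref{final}. By \eqref{heat} in that frame, the result is the same combination of the components of $(C^{\mathsf c})^{1/2}a_m$. By Proposition \ref{local}, each of these is a regular multiple of $\mathsf M_m(t^{\mathsf c})$. \qed

\subsection{Explicit calculations}\label{examples}
By \eqref{am}, the span of the $b$ series obtained from \eqref{Pn} by $Q\mapsto\zeta^jQ$ is preserved by the monodromy of their coefficients in $A_2$.

For $\zeta=1$, the span has dimension $1$. The three exponents allowed for $P_0$ by Theorem \ref{fg}(iv) have sum $0$, so
$$P_0=\big(q(1+27q)\big)^{-1/12}.$$
The coefficients of $P_n/P_0$ are then rational in $q$. They have a pole of order at most $n$ at $-\frac1{27}$ and no other pole. Hence $\cF^1_g\in\CC[L^3][A_2]$ for $g\geq2$, with $L$-degree at most $6g-6$.

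For $\zeta=-1$, formula \eqref{gv} and the known invariants $n_{g,d}$ give
$$\cF_1^{-1}=-\tfrac1{12}\log Q+\tfrac34Q-\tfrac{11}8Q^2-3Q^3+\tfrac{237}{16}Q^4+\tfrac{279}{10}Q^5+\cdots .$$
The branches of $P_0$ span the solutions of a Fuchsian equation of order $2$. Its exponents at $0,-\frac1{27},\infty$ are at least
$$\big(-\tfrac1{24},\tfrac{11}{24}\big),\qquad\big(-\tfrac16,\tfrac1{12}\big),\qquad\big(\tfrac16,\tfrac12\big).$$
These numbers have sum $1$. By the Fuchs relation, they are the exponents and there are no other singular points. Therefore
\begin{multline*}
P_0=q^{-1/24}(1+27q)^{-1/6}\Big({}_2F_1\big(-\tfrac1{24},\tfrac7{24};\tfrac12;-27q\big)\\
+\tfrac34\,q^{1/2}\,{}_2F_1\big(\tfrac{11}{24},\tfrac{19}{24};\tfrac32;-27q\big)\Big),
\end{multline*}
an algebraic function with octahedral projective monodromy. Only $n_{0,1}=3$ was needed to fix the constant $\frac34$. The formula reproduces the coefficients of $Q^2,\ldots,Q^5$ above, which involve the $n_{g,d}$ up to genus $6$.

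\end{document}
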